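\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\ti}{\widetilde}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\title{Inverse Boundary Spectral Problem for Riemannian Polyhedra\\ with Osgood Continuous Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

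{\small We prove that the eigenvalues of a Riemannian polyhedron and the values of its eigenfunctions on an open part of the boundary determine its metric and density, provided that these are Osgood continuous (for instance, Lipschitz or log-Lipschitz) on each simplex. Nothing is assumed about their behaviour across the interfaces. In dimensions $n\ge3$ the statement fails for every modulus of continuity that is not Osgood. For the Neumann Laplace--Beltrami operator in dimension two we prove uniqueness for all bounded measurable metrics. The main tool is an extension of Tataru's unique continuation theorem to Osgood coefficients.}

\section{Introduction}

Gel'fand's inverse problem asks whether a Riemannian manifold is determined by the eigenvalues of its Laplacian and the boundary values of the eigenfunctions. For smooth manifolds it was solved by the boundary control method \cite{Bel,BK}, combined with Tataru's unique continuation theorem \cite{Ta}. The regularity of the metric was lowered to the Zygmund class $C^2_*$ in \cite{AKKLT}. Recently Honda and Lu \cite{HL} treated Lipschitz metrics, with interior data, under a synthetic lower bound on the Ricci curvature. That bound prevents geodesics from branching. For the harder problem at zero frequency, the preprints \cite{O1,O2} give uniqueness for smooth metrics and non-uniqueness for bounded measurable conductivities in dimension three.

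A medium with several components has a discontinuous metric, and its geodesics do branch. Kirpichnikova and Kurylev \cite{KK} modelled such a medium by a Riemannian polyhedron. They proved uniqueness when the polyhedron is admissible, the metric is smooth on each simplex, and it jumps at every point of every interface. Their proof detects interfaces by reflected Gaussian beams. They also allowed interfaces across which the metric is smooth everywhere, or non-smooth everywhere, and left the mixed case open.

In this paper we remove all conditions on the interfaces and find the regularity needed inside the simplices. A \emph{modulus} is a continuous, increasing, concave function $\omega$ with $\omega(0)=0$. It is an \emph{Osgood modulus} if
\[
\int_0^1\frac{ds}{\omega(s)}=\infty .
\]
Examples are $s$ and, near zero, $s\log(1/s)$. A function \emph{has modulus} $\omega$ if its increments are bounded by a constant times $\omega$.

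Precise definitions are given in section \ref{prelim}. Briefly, a Riemannian polyhedron $\M$ consists of finitely many $n$-simplices, glued in pairs along $(n-1)$-faces. Each simplex carries a metric $g$ and a density $\rho$, which define the measure $\mu=\rho\vol_g$. We let $A$ be the weighted Laplacian $-\rho^{-1}\dv_g\rho\nabla_g$, with the Dirichlet condition on a union $D$ of boundary faces and the Neumann condition on the others. The setting of \cite{KK} is $\rho=1$, $D=\emptyset$. Let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $A$ and $\vp_k$ real orthonormal eigenfunctions. Let $\Gamma$ be a non-empty open subset of the union of the open Neumann faces.

\begin{definition}\label{data}
The \emph{local boundary spectral data} (LBSD) of $\M$ are $(\Gamma,\{\lambda_k,\vp_k|_\Gamma\}_{k\ge1})$. The LBSD of $\M$ and $\ti\M$ are \emph{equivalent} if there are a homeomorphism $\varkappa:\Gamma\to\ti\Gamma$ and a choice of the eigenbases such that
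\[
\ti\lambda_k=\lambda_k,\qquad \ti\vp_k\circ\varkappa=\vp_k|_\Gamma,\qquad k=1,2,\dots
\]
\end{definition}

Complex changes of basis, as in \cite{KK}, give the same notion. In both cases the condition is that the eigenvalues and the kernels $\sum_{\lambda_k=\lambda}\vp_k(z)\vp_k(z')$ on $\Gamma\times\Gamma$ agree.

Denote by $N$ the completion of the complement of the $(n-2)$-skeleton of $\M$ in its length metric. If $\M$ is admissible in the sense of \cite{KK}, then $N=\M$. Our main result is the following.

\begin{theorem}\label{main}
Let $\M$ and $\ti\M$ be Riemannian polyhedra such that, on each $n$-simplex, the metric and the density have a common Osgood modulus. If their LBSD are equivalent, then there is an isometry $X:N\to\ti N$ with
\[
X|_\Gamma=\varkappa,\qquad X_*\mu=\ti\mu,\qquad \ti\vp_k\circ X=\vp_k,\quad k=1,2,\dots
\]
It maps the closure of $D$ onto that of $\ti D$. In particular, if $\M$ and $\ti\M$ are admissible, they are isometric.
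\end{theorem}

Neither the Osgood condition nor the gluing in pairs can be dropped.

\begin{theorem}\label{sharp}
\begin{enumerate}
\item[(a)] Let $n\ge3$, and let $\omega$ be a modulus that is not Osgood. On the $n$-cube there are a metric $g$ and densities $\rho,\ti\rho$, all with modulus $\omega$, and a choice of $D$, for which the LBSD are equivalent but the total masses differ.
\item[(b)] Let $n\ge2$, and allow an $(n-1)$-face to lie in more than two simplices. Then there are two non-homeomorphic piecewise flat polyhedra, with $\rho=1$ and $D=\emptyset$, whose spectral data on the whole boundary are equivalent.
\end{enumerate}
\end{theorem}

In dimension two the problem of \cite{KK} needs no regularity at all.

\begin{theorem}\label{two}
Let $n=2$, $\rho=\ti\rho=1$ and $D=\ti D=\emptyset$. Let $g$ and $\ti g$ be measurable, bounded and uniformly positive on each triangle. If the LBSD are equivalent, there is a bi-Lipschitz homeomorphism $X:N\to\ti N$ with $X|_\Gamma=\varkappa$ and $X^*\ti g=g$ almost everywhere.
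\end{theorem}

We add several comments.
\begin{enumerate}
\item In Theorem \ref{main} the metric may jump on an arbitrary part of an interface. This answers open problem (ii) of \cite{KK}. The two triangulations need not be related, and the modulus may vary from simplex to simplex.

\item One cannot recover more than $N$, because identifications along the $(n-2)$-skeleton do not affect $A$.

\item To our knowledge, the theorem is new even for a manifold with a single Lipschitz metric. The same proof removes the curvature hypothesis from the uniqueness theorem of \cite{HL}; see Theorem \ref{general}.

\item The example in Theorem \ref{sharp}(a) changes only the density, and it uses Dirichlet faces. For $n\ge3$, $\rho=1$ and $D=\emptyset$ we do not know whether uniqueness survives below the Osgood class.

\item The proof of Theorem \ref{main} has two new parts. The first is Theorem \ref{ucp}, unique continuation for the wave equation with Osgood coefficients. Elliptic results in this class are in \cite{Tar,Je}. The second is Proposition \ref{algebra}, a metric argument that replaces both Gaussian beams and the non-branching of geodesics. It applies to an algebra of distance functions of the kind introduced by Belishev \cite{BelW}.
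\end{enumerate}

Section \ref{prelim} fixes the setting, and section \ref{UC} proves unique continuation. In section \ref{dist} we recover distance functions from the data, and in section \ref{global} we prove Theorem \ref{main}. Section \ref{further} contains the generalization, the proofs of Theorems \ref{sharp} and \ref{two}, and open problems.

\section{Preliminary constructions}\label{prelim}

\subsection{Riemannian polyhedra}

Let $\M$ be a finite simplicial complex which is the union of its closed $n$-simplices $\Omega_i$, $n\ge2$. Every $(n-1)$-simplex is assumed to lie either in two of the $\Omega_i$ (an \emph{interface}) or in one (a \emph{boundary face}). The complement $\M^{\rm reg}$ of the $(n-2)$-skeleton is assumed to be connected. Each $\Omega_i$ carries a metric $g$ and a density $\rho$, bounded and uniformly positive in barycentric coordinates.

The space $H^1(\M)$ consists of the functions that are in $H^1(\Omega_i)$ for all $i$ and whose traces agree on the interfaces. Let $\cH$ be the subspace of functions vanishing on $D$. The operator $A$ in $L^2(\mu)$ is defined by the form
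\begin{equation}\label{form}
\mathbb D[u,v]=\int\langle\nabla u,\nabla v\rangle_g\,d\mu,\qquad u,v\in\cH .
\end{equation}
Its spectrum is discrete by Rellich's theorem.

\subsection{Piecewise Osgood manifolds}

Most of the proof uses only the following structure.

\begin{definition}\label{pom}
A \emph{piecewise Osgood manifold} is a connected Lipschitz manifold with boundary $R$, with a closed subset $\Sigma\supset\p R$, and a metric $g$ and a density $\rho$ on $R\setminus\Sigma$. We require an atlas of charts onto balls and half-balls, with transition maps of class $C^1$ off $\Sigma$, such that in each chart:
\begin{itemize}
\item $\Sigma$ is empty or equals $\{x_n=0\}$;
\item on each component of the complement of $\Sigma$, $g$ and $\rho$ are bounded, uniformly positive, and have a common Osgood modulus.
\end{itemize}
\end{definition}

Let $d(x,y)$ be the infimum of the lengths of the Lipschitz paths from $x$ to $y$ that spend a null set of times in $\Sigma$. In a chart, $d$ is locally comparable to the Euclidean distance. Since $g$ is continuous off $\Sigma$, the measure $\vol_g$ is the $n$-dimensional Hausdorff measure of $d$. For the same reason, if $a$ is locally Lipschitz, then $|\nabla a|_g$ is a.e.\ its pointwise Lipschitz constant, and
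\begin{equation}\label{lip}
|\nabla a|_g\le1\ \text{a.e.}\quad\Longleftrightarrow\quad |a(x)-a(y)|\le d(x,y)\ \text{ for all }x,y .
\end{equation}
Let $N$ be the completion of $(R,d)$. The set $R$ is open in $N$, and we extend $\mu=\rho\vol_g$ by zero. We make the following assumptions.
\begin{enumerate}
\item[(H)] $N$ is compact and $\mu$ is finite. The form \eqref{form} is given on a closed subspace $\cH\subset H^1(R,\mu)$ which contains the compactly supported $H^1$ functions (supports may meet $\p R$) and is stable under multiplication by Lipschitz functions on $N$. The associated operator $A$ has discrete spectrum.
\end{enumerate}

For a polyhedron as in Theorem \ref{main}, take $R=\M^{\rm reg}\setminus D$, and let $\Sigma$ be its intersection with the $(n-1)$-skeleton. Then (H) holds. By \eqref{lip}, deleting $D$ does not change the distance, so $N$ is the space of the introduction. Admissibility means that $(\M^{\rm reg},d)$ is a metric subspace of $\M$, and then $N=\M$. The $(n-2)$-skeleton has zero capacity, so Lipschitz functions on $N$ are dense in $H^1(\M)$.

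\subsection{Waves}

We use two standard facts. First, the De Giorgi--Nash--Moser estimates \cite[Ch.~8]{GT}, with reflection at $\p R$, show that $\mathcal D(A^j)$ embeds continuously in $C(R)$ for some $j$. Second, waves have speed at most one:
\begin{equation}\label{speed}
\cos(t\sqrt A)f=0\quad\text{a.e. on }\{x:\ d(x,\supp f)>|t|\}.
\end{equation}
Indeed, let $u=\cos(t\sqrt A)f$ with $f\in\cH$, and let $a=d(\cdot,\supp f)$. The energy
$\int e^{s(a-t)}(u_t^2+|\nabla u|_g^2)\,d\mu$
is non-increasing in $t$ for every $s>0$. Letting $s\to\infty$ gives \eqref{speed}, and general $f$ follow by approximation.

\section{Unique continuation with Osgood coefficients}\label{UC}

In this section $z=(t,x)\in\R^{1+n}$ and $x=(x',x_n)$. We write $B_r$ for the ball $|z|<r$. The operators $\nabla$ and $\dv$ act in $x$. Let
\[
P=m(x)\p_t^2-\dv\big(a(x)\nabla\big),
\]
where $m>0$ and $a$ is a symmetric positive matrix.

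\begin{theorem}\label{ucp}
Let $m$ and $a$ have a common Osgood modulus. Let $\Psi_0$ be $C^1$ near $z_0$, with $\Psi_0(z_0)=0$ and $m(\p_t\Psi_0)^2<a\nabla\Psi_0\cdot\nabla\Psi_0$ at $z_0$. If $u\in H^1$ solves $Pu=0$ near $z_0$ and vanishes where $\Psi_0>0$, then $u=0$ near $z_0$.
\end{theorem}

At a given frequency, the coefficients behave like Lipschitz ones on sufficiently small balls. On such a ball we use Tataru's Carleman estimate \cite{Ta} to propagate smallness of the low-frequency part of $u$, in the manner of \cite{BKL,LL}. Each step lowers the frequency by a fixed factor. The Osgood condition says exactly that the lengths of the steps have infinite sum. Step lengths adapted to the frequency are also used in the elliptic argument of \cite{Je}.

Fix $\beta\in[0,1)$ and set
\begin{gather*}
\nu=\frac{1-\beta^2}{10},\qquad \Theta=x_n+\beta t,\qquad \phi=\alpha(t)+\psi(x),\\
\alpha=\beta t-\frac{t^2}2,\qquad \psi=x_n+\frac{x_n^2}2-\frac{\nu|x'|^2}2 .
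\end{gather*}
Let $G_\sigma$ be convolution in $t$ with $(2\pi\sigma)^{-1/2}e^{-t^2/2\sigma}$, let $G_0$ be the identity, and put $Q=G_{\nu/\tau}$. In the next two lemmas, constants depend only on $n$ and $\beta$, and the coefficients satisfy, for $|x|,|y|<1$,
\begin{equation}\label{coef}
|m-1|+|a-I|\le\eta,\qquad |m(x)-m(y)|+|a(x)-a(y)|\le\eta\big(|x-y|+\tau^{-1}\big).
\end{equation}

\subsection{A Carleman estimate}

\begin{lemma}\label{carleman}
There are $r\in(0,1/4)$ and $\eta,\tau_0,C>0$ with the following property. Let $\tau\ge\tau_0$ and assume \eqref{coef}. If $w\in H^1$ and $f_0,f\in L^2$ are supported in $B_r$ and $Pw=f_0+\dv f$, then
\[
\|Qe^{\tau\phi}w\|+\|Qe^{\tau\phi}\nabla w\|\le C\tau\Big(\|e^{\tau\phi}f_0\|+\|e^{\tau\phi}f\|+e^{-\nu r^2\tau}\|e^{\tau\phi}w\|\Big).
\]
\end{lemma}

\begin{proof}
Since $Qt=(t+\nu\tau^{-1}\p_t)Q$, we have $Qe^{\tau\alpha}\p_t=ZQe^{\tau\alpha}$, where
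\[
Z=\gamma\p_t+\tau(t-\beta),\qquad\gamma=1+\nu .
\]
So $y=Qe^{\tau\alpha}w$ solves
\begin{equation}\label{eqy}
mZ^2y-\dv(a\nabla y)=h_0+\dv h,
\end{equation}
with $(h_0,h)=Qe^{\tau\alpha}(f_0,f)$. Write $\|y\|_\psi=\|e^{\tau\psi}y\|$ and
\[
T(y)=\sum_{j=1,2}\big(\|t^jy\|_\psi+\tau^{-j}\|\p_t^jy\|_\psi\big).
\]
An integration by parts gives $\|t\p_ty\|_\psi\le C\tau T(y)$, so that $\|Z^2y\|_\psi\le C\tau^2(\|y\|_\psi+T(y))$. We claim that there is $r_0>0$ such that
\begin{equation}\label{claim}
\tau^3\|y\|_\psi^2+\tau\|\nabla y\|_\psi^2\le C\big(\|h_0\|_\psi^2+\tau^2\|h\|_\psi^2+\tau^3T(y)^2\big)
\end{equation}
for every solution of \eqref{eqy} that is Schwartz in $t$ with values in $H^1$ and is supported in $|x|\le r_0$.

\emph{Step 1. Constant coefficients, $h=0$.} We may divide by $m$, so let $m=1$. Let $y$ be smooth and supported in $|x|\le2r_0$, and put $v=e^{\tau\psi}y$. Let $H=\mathrm{diag}(-\nu,\dots,-\nu,1)$ be the Hessian of $\psi$. Then $e^{\tau\psi}h_0=(L_++L_-)v$, with symmetric and skew parts
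\begin{align*}
L_+&=\gamma^2\p_t^2+\tau^2(t-\beta)^2-\dv a\nabla-\tau^2a\nabla\psi\cdot\nabla\psi,\\
L_-&=\gamma\tau\big(2(t-\beta)\p_t+1\big)+2\tau a\nabla\psi\cdot\nabla+\tau\,\mathrm{tr}(aH).
\end{align*}
Computing the commutator, we get $\|h_0\|_\psi^2=\|L_+v\|^2+\|L_-v\|^2+4\tau J$, where
\[
J=\int H(a\nabla v,a\nabla v)+\tau^2\int H(a\nabla\psi,a\nabla\psi)v^2-\gamma^3\|\p_tv\|^2-\gamma\tau^2\|(t-\beta)v\|^2 .
\]
For small $\eta$ and $r_0$ we have
\[
H(a\nabla\psi,a\nabla\psi)\ge1-\nu,\qquad a\nabla\psi\cdot\nabla\psi\le2,\qquad H(a\xi,a\xi)\ge-2\nu\,a\xi\cdot\xi .
\]
Moreover,
\begin{gather*}
\int a\nabla v\cdot\nabla v\le\|L_+v\|\|v\|+2\tau^2\|v\|^2+\gamma^2\|\p_tv\|^2,\\
\|(t-\beta)v\|^2\le(\beta^2+\nu)\|v\|^2+C\|tv\|^2 .
\end{gather*}
Since $1-5\nu-\gamma(\beta^2+\nu)\ge2\nu$, it follows that
\[
J\ge2\nu\tau^2\|v\|^2-2\nu\|L_+v\|\|v\|-C\tau^2T(y)^2 .
\]
The middle term is absorbed by the first term and $\|L_+v\|^2$. Hence
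\begin{equation}\label{L2}
\tau^3\|y\|_\psi^2\le C\big(\|h_0\|_\psi^2+\tau^3T(y)^2\big).
\end{equation}

\emph{Step 2. Constant coefficients, general $h$.} Let $y_1$ be the mollification of $y$ in $x$ at scale $\ve/\tau$, where $\ve\le1$. The weight $e^{\tau\psi}$ changes by a bounded factor on this scale. Therefore $\|y-y_1\|_\psi\le C\ve\tau^{-1}\|\nabla y\|_\psi$, and \eqref{L2} gives
\[
\tau^3\|y_1\|_\psi^2\le C\big(\|h_0\|_\psi^2+\ve^{-2}\tau^2\|h\|_\psi^2+\tau^3T(y)^2\big).
\]
Testing \eqref{eqy} with $e^{2\tau\psi}y$ gives
\[
\|\nabla y\|_\psi^2\le C\big(\tau^2\|y\|_\psi^2+\tau^2T(y)^2+\tau^{-2}\|h_0\|_\psi^2+\|h\|_\psi^2\big).
\]
For a small fixed $\ve$, these three inequalities imply \eqref{claim}.

\emph{Step 3. Freezing the coefficients.} Take functions $\chi_i(x)$ with $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\le C\tau L^{-2}$, supported in balls of radius $L\tau^{-1/2}$. Here $L\ge1$ is a parameter. Let $m_i,a_i$ be the values of the coefficients at the centres, and let $y_i=\chi_iy$. Then
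\begin{align*}
m_iZ^2y_i-\dv(a_i\nabla y_i)={}&\chi_ih_0-(h+a\nabla y)\cdot\nabla\chi_i+(m_i-m)Z^2y_i\\
&+\dv\big(\chi_ih-y\,a\nabla\chi_i+(a-a_i)\nabla y_i\big).
\end{align*}
By \eqref{coef}, $|m-m_i|+|a-a_i|\le2\eta L\tau^{-1/2}$ on the support of $\chi_i$. Apply Step 2 to each $y_i$ and sum. We obtain \eqref{claim} with the additional term
\[
C(L^{-2}+\eta^2L^2)\big(\tau^3\|y\|_\psi^2+\tau\|\nabla y\|_\psi^2+\tau^3T(y)^2\big)
\]
on the right. Choosing $L$ large, and then $\eta$ small, proves \eqref{claim}.

\emph{Step 4.} Return to $y=Qe^{\tau\alpha}w$. Split the time axis at $|t|=2r$ and the dual axis at frequency $2r\tau$. The Gaussian decay of the kernel and of the symbol of $Q$ gives
\[
T(y)\le8r\|y\|_\psi+C_re^{-\nu r^2\tau}\|e^{\tau\phi}w\| .
\]
Fix $r\le r_0$ so small that the first term is absorbed in \eqref{claim}. As $\|Q\|\le1$, the lemma follows.
\end{proof}

\subsection{One step of propagation}

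\begin{lemma}\label{step}
There are $\delta,c\in(0,1)$ and $\eta,\tau_0>0$ with the following property. Let $\tau\ge\tau_0$ and assume \eqref{coef}. If
\[
\|V\|_{H^1(\R\times\{|x|<1\})}\le1,\qquad \|V\|_{H^1(B_1\cap\{\Theta>\delta\})}+\|PV\|_{L^2(B_1)}\le e^{-2\tau},
\]
then $\|G_{1/\tau}V\|_{H^1(B_\delta)}\le e^{-c\tau}$.
\end{lemma}

\begin{proof}
Take $r,\eta$ from Lemma \ref{carleman} and put $\kappa=\nu r^2/32$. The number $\delta\le\kappa/8$ is chosen below, and $\tau$ is large in terms of $\delta$. We have $|\phi|\le1$ on $B_r$. From
\[
\phi=\Theta\Big(1+\frac\Theta2-\beta t\Big)-\frac{(1-\beta^2)t^2+\nu|x'|^2}2
\]
we get $\phi\le2\delta-\nu|z|^2/4$ on $B_r\cap\{\Theta\le\delta\}$.

Let $\chi\in C_0^\infty(B_r)$ equal $1$ on $B_{r/2}$, and put $w=\chi V$. Then $Pw=f_0+\dv f$, where
\[
f_0=\chi PV+m(2\chi_tV_t+\chi_{tt}V)-a\nabla\chi\cdot\nabla V,\qquad f=-Va\nabla\chi .
\]
Estimating separately on $\{\Theta>\delta\}$ and $\{\Theta\le\delta\}$, we see that the right side in Lemma \ref{carleman} is at most $C\tau e^{(2\delta-2\kappa)\tau}$. Let $W(t)$ be the restriction of $(w,\nabla w)(t,\cdot)$ to $|x|<\delta$, regarded as an element of $L^2$. There $\psi\ge-2\delta$, so
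\begin{equation}\label{QW}
\|Qe^{\tau\alpha}W\|\le e^{-\kappa\tau}.
\end{equation}

Consider the entire $L^2$-valued function $E$ and the subharmonic function $\Phi$ given by
\[
E(\zeta)=\int e^{\tau(\zeta t-t^2/2)}W(t)\,dt,\qquad\Phi=\tau^{-1}\log\|E\| .
\]
They satisfy three estimates.
\begin{enumerate}
\item[(i)] $\Phi(\zeta)\le3\delta+(\re\zeta)^2/2$ for all $\zeta$. This is immediate.

\item[(ii)] $\|E\|+\tau^{-1}\|E'\|\le e^{3\delta\tau}$ for $0\le\re\zeta\le\beta$. For $\beta=0$ this is again immediate. For $\beta>0$ we have $t\re\zeta\le2\delta$ when $t\le2\delta/\beta$, while the norm of $W$ on $t>2\delta/\beta$ is at most $Ce^{-2\tau}$.

\item[(iii)] $\Phi\le-\kappa/20$ on the segment $S=\{\beta+is:|s|\le s_0\}$, where $\nu s_0^2=\kappa$. Indeed, $E(\beta-is)$ is the Fourier transform of $e^{\tau\alpha}W$ at $\tau s$. So \eqref{QW} gives $\|E\|_{L^2(S)}^2\le Ce^{-\kappa\tau}$. Now combine (ii) with
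\[
\sup_S\|E\|^2\le C\|E\|_{L^2(S)}\big(\|E\|_{L^2(S)}+\|E'\|_{L^2(S)}\big).
\]
\end{enumerate}

We claim that there are $c_1,\ve_0>0$, independent of $\delta$, such that
\begin{equation}\label{gain}
\Phi(\zeta)\le3\delta+2\ve^2-c_1\ve\qquad\text{if }|\zeta|\le\ve/10,\quad\ve\le\ve_0 .
\end{equation}
If $\beta=0$, apply the maximum principle, with (i) and (iii), in the two halves of the disc $|\zeta|<\ve$. The harmonic measure of the diameter is at least $1/2$ at the points in question.

If $\beta>0$, we use the ``watermelon'' argument of analytic microlocal analysis (see \cite{Sj}). In the rectangle $(0,\beta)\times(-s_0,s_0)$, (ii) and (iii) give $\Phi\le3\delta-\kappa\varpi/20$, where $\varpi$ is the harmonic measure of the side $S$. By Hopf's lemma, $\varpi(\zeta)\ge c'\re\zeta$ near $0$. Together with (i) this gives, near $0$,
\[
\Phi(\zeta)\le3\delta+\tfrac12(\re\zeta)^2-c''(\re\zeta)_+ .
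\]
Averaging over the circle of radius $\ve$ about $\zeta$ proves \eqref{gain}.

Fix $\ve\le\min(\ve_0,c_1/4)$, and then $\delta\le\min(\kappa/8,\ve/20,c_1\ve/12)$. Then $\Phi\le-c_1\ve/4$ on $|\zeta|\le2\delta$. Since
\[
G_{1/\tau}W(t)=(\tau/2\pi)^{1/2}e^{-\tau t^2/2}E(t),
\]
Cauchy's estimate shows that $G_{1/\tau}w$ is exponentially small in $H^1(B_\delta)$. So is $G_{1/\tau}((1-\chi)V)$, because $\chi=1$ for $|x|<\delta$, $|t|<r/4$, and $\delta<r/8$.
\end{proof}

\subsection{Proof of Theorem \ref{ucp}}

After linear changes of variables and multiplication of $P$ and $\Psi_0$ by constants, we may assume that $z_0=0$, $m(0)=1$, $a(0)=I$ and $d\Psi_0(0)=d\Theta$ for some $\beta\in[0,1)$. Let $\omega$ be an Osgood modulus with $|m(x)-m(y)|+|a(x)-a(y)|\le\omega(|x-y|)$. We may assume that $\omega(s)/s\to\infty$ as $s\to0$, since otherwise a multiple of $s\log(1/s)$ will do. Take $\delta,c,\eta$ from Lemma \ref{step}.

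Put $\Psi=\Psi_0-|z|^2$. Choose $b\in(0,1)$ so small that, on the cylinder $|t|,|x|\le4b$, the hypotheses on $u$ hold and
\[
|d\Psi-d\Theta|\le\delta/2,\qquad|m-1|+|a-I|\le\eta .
\]
Let $w=\chi_0(t)u$, where $\chi_0\in C_0^\infty(-4b,4b)$ equals $1$ on $(-3b,3b)$. Normalize $u$ so that $\|w\|_{H^1}\le1$. Then $Pw\in L^2$ is supported in $|t|\ge3b$, and $\Psi\le-|z|^2$ on $\supp w$. Put
\[
K_\theta=\{z\in B_{2b}:\ \Psi(z)>-\theta\}.
\]

\emph{Claim.} There is $\ell_*>0$ such that the following holds for all large $\tau$. Suppose that
\[
\tau^{-1}\le\ell\le\ell_*,\quad\omega(\ell/\tau)\le\eta/\tau,\quad0\le\sigma\le\ell_*^2/\tau,\quad\theta'=\theta+\delta\ell/2\le b^2/2 .
\]
Then
\begin{equation}\label{ind}
\|G_\sigma w\|_{H^1(K_\theta)}\le e^{-3\tau}\quad\Longrightarrow\quad\|G_{\sigma+\ell^2/\tau}w\|_{H^1(K_{\theta'})}\le e^{-c\tau/2}.
\end{equation}

To prove it, cover $K_{\theta'}$ by $O(\ell^{-n-1})$ balls of radius $\delta\ell$ with centres $p\in K_{\theta'}$. If $|p|\ge3b/2$, then $w=0$ within distance $b^2/4$ of $p$. For small $\ell_*$, the Gaussian tail then bounds the $H^1$ norm of $G_{\sigma+\ell^2/\tau}w$ on this ball by $e^{-\tau}$.

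If $|p|<3b/2$, apply Lemma \ref{step} to $V(z)=\ell^{(n+1)/2}(G_\sigma w)(p+\ell z)$. Its hypotheses hold for the following reasons.
\begin{itemize}
\item The rescaled coefficients satisfy \eqref{coef}, since concavity gives
\[
\omega(\ell s)\le(1+\tau s)\,\omega(\ell/\tau)\le\eta(s+\tau^{-1}).
\]
\item If $z\in B_1$ and $\Theta(z)>\delta$, then $\Psi(p+\ell z)\ge\Psi(p)+\delta\ell/2$. Hence $p+\ell z\in K_\theta$.
\item For small $\ell_*$, $\|PG_\sigma w\|_{L^2(B_{2b})}\le Ce^{-b^2/4\sigma}\le e^{-3\tau}$.
\end{itemize}
So the norm on this ball is at most $\ell^{-1}e^{-c\tau}$. Summing over the balls and using $\ell\ge\tau^{-1}$ proves the claim.

Now put $\Lambda=6/c$ and $\tau_k=\Lambda^k$. For large $k$ define $s_k$ by $\omega(s_k)=\eta/\tau_k$, and let $\ell_k=\tau_ks_k$. Then $\ell_k=\eta s_k/\omega(s_k)\to0$. On the other hand,
\[
\int_{s_{k+1}}^{s_k}\frac{ds}{\omega(s)}\le\frac{s_k}{\omega(s_{k+1})}=\frac\Lambda\eta\,\ell_k ,
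\]
so $\sum\ell_k=\infty$ by the Osgood condition. The sum still diverges if we discard the indices with $\ell_k<\tau_k^{-1}$.

Given a large $k_*$, choose remaining indices $k_1>k_2>\dots>k_J\ge k_*$ with
\[
b^2/4\le\sum_i\delta\ell_{k_i}/2\le b^2/2 .
\]
Apply \eqref{ind} successively with $(\tau,\ell)=(\tau_{k_i},\ell_{k_i})$. We start from $\sigma=\theta=0$, which is allowed because $w=0$ on $K_0$. Each conclusion gives the next hypothesis, since $c\tau_{k_i}/2\ge3\tau_{k_{i+1}}$. Before step $i$ the accumulated variance is $\sum_{j<i}\ell_{k_j}^2/\tau_{k_j}\le\ell_*^2/\tau_{k_i}$, as required. At the end we have
\[
\|G_\sigma w\|_{H^1(K_{b^2/4})}\le e^{-c\tau_{k_*}/2}\qquad\text{for some }\sigma\le2\ell_*^2/\tau_{k_*}.
\]
Letting $k_*\to\infty$ gives $w=0$ on $K_{b^2/4}$, which is a neighbourhood of $0$. \qed

\subsection{Continuation through the interfaces}

Let $R$ be a piecewise Osgood manifold. A \emph{wave} is a function $u\in H^1_{\rm loc}((-T,T)\times R)$ such that
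\[
\iint\big(\langle\nabla u,\nabla v\rangle_g-u_tv_t\big)\,d\mu\,dt=0
\]
for all compactly supported Lipschitz functions $v$, whose supports may meet $\p R$. In a chart this is the equation $Pu=0$ with $m=\rho\sqrt{\det g}$ and $a=mg^{-1}$.

\begin{proposition}\label{cone}
Let $O$ be a non-empty open subset of $R$ or of $\p R$. If a wave $u$, or its trace, vanishes on $(-T,T)\times O$, then $u=0$ on $\{|t|+d(x,O)<T\}$.
\end{proposition}

\begin{proof}
Define the arrival time
\[
s(x)=\min\big(T,\ \inf\{|t|:(t,x)\in\supp u\}\big).
\]
We first show that, in a chart without interfaces, $s$ is locally Lipschitz and $|\nabla s|_g\le1$.

Fix $\Lambda>1$, and work in a small coordinate ball on which $|\xi|_g>|\xi|/\Lambda$ for all covectors $\xi\ne0$. The function $s_\ve=\min(T,\sqrt{s^2+\ve^2})$ is lower semicontinuous. Given $x$ in this ball, let $b$ be a smooth function on $[0,3r)$ with $b(\varrho)=\varrho$ for $\varrho\le2r$, $b'\ge1$, and $b\to\infty$ at $3r$. Here $r$ is small and locally independent of $x$. The function $y\mapsto s_\ve(y)+\Lambda b(|y-x|)$ attains its minimum $s_*$ at some point $y_0$.

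Suppose that $y_0\ne x$. Then $s_\ve(y_0)<T$, so there is $(t_0,y_0)\in\supp u$ with $\sqrt{t_0^2+\ve^2}=s_\ve(y_0)$. The function
\[
\Psi_0(t,y)=s_*-\sqrt{t^2+\ve^2}-\Lambda b(|y-x|)
\]
vanishes at $(t_0,y_0)$ and is non-positive on $\supp u$. Also $|\p_t\Psi_0|<1<|\nabla\Psi_0|_g$. This contradicts Theorem \ref{ucp}. Hence $y_0=x$, and $s_\ve(x)\le s_\ve(y)+\Lambda|x-y|$ for $|x-y|\le2r$. Let $\ve\to0$. We may make $g$ Euclidean at any given point and take $\Lambda$ close to $1$, so the assertion follows.

In particular, $s$ has one-sided limits $s_\pm(p)$ at each $p\in\Sigma$. Suppose that $s_-(p)>T'>s_+(p)$. Then $u=0$ for $|t|<T'$ on the lower half of a small coordinate ball about $p$. On that half, replace $m$ and $a$ by the even reflections of their values on the upper half. The new coefficients have an Osgood modulus on the whole ball, and $u$ is still a solution for $|t|<T'$. By the first part, its arrival time, truncated at $T'$, is continuous. Hence $s_+(p)\ge T'$, a contradiction. By symmetry, $s_-=s_+$.

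If $O\subset\p R$, extend $u$ by zero across $O$. The extension is a solution for the reflected coefficients, so the same argument gives $s_+=T$ on $O$.

Thus $s|_{R\setminus\Sigma}$ extends to a locally Lipschitz function on $R$, which equals $T$ on $O$ and satisfies $|\nabla s|_g\le1$. By \eqref{lip}, $s\ge T-d(\cdot,O)$.
\end{proof}

\section{Distance functions from the spectral data}\label{dist}

Let $R$ and $\ti R$ be piecewise Osgood manifolds satisfying (H). Let $\Gamma$ be a non-empty open subset of $R$ or of $\p R$, and likewise $\ti\Gamma$. Assume that the data are equivalent in the sense of Definition \ref{data}. Define a unitary operator $U:L^2(\mu)\to L^2(\ti\mu)$ by $U\vp_k=\ti\vp_k$. Then $UA=\ti AU$. If $f\in\mathcal D(A^\infty)$, its eigenfunction expansion converges in $C(R)$. Therefore
\begin{equation}\label{trace}
(Uf)\circ\varkappa=f|_\Gamma,\qquad f\in\mathcal D(A^\infty).
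\end{equation}

For $f\in L^2(\mu)$ and $\theta\in C_0^\infty(\R)$ put
\[
f_\theta=\int\theta(t)\cos(t\sqrt A)f\,dt\in\mathcal D(A^\infty).
\]
Clearly $(Uf)_\theta=Uf_\theta$. Write $O^T=\{x\in N:d(x,O)<T\}$.

\begin{lemma}\label{control}
Let $O$ be a non-empty open subset of $R$ or of $\p R$. Then $f=0$ a.e.\ on $O^T$ if and only if $f_\theta|_O=0$ for all $\theta\in C_0^\infty(-T,T)$.
\end{lemma}

\begin{proof}
Necessity follows from \eqref{speed}. For sufficiency, let $\theta_\ve$ be an even mollifier supported in $(-\ve,\ve)$. The wave $\cos(t\sqrt A)f_{\theta_\ve}=f_{\theta_\ve(\cdot-t)}$ vanishes on $O$ for $|t|<T-\ve$. By Proposition \ref{cone}, $f_{\theta_\ve}=0$ on $O^{T-\ve}$. Let $\ve\to0$.
\end{proof}

We identify bounded functions with multiplication operators. Put
\[
\A=\{a\in C(N):\ UaU^*=\ti a\ \text{ for some }\ti a\in C(\ti N)\}.
\]
This is a closed unital subalgebra of $C(N)$. The map $a\mapsto\ti a$ is an isometric isomorphism onto the analogous algebra $\ti\A\subset C(\ti N)$.

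\begin{lemma}\label{closure}
\begin{enumerate}
\item[(a)] If $z\in\Gamma$, then $d(\cdot,z)\in\A$, and its image is $\ti d(\cdot,\varkappa z)$.
\item[(b)] If $a\in\A$ and $\{a>0\}\ne\emptyset$, then $d(\cdot,\{a>0\})\in\A$, and its image is $\ti d(\cdot,\{\ti a>0\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $O\subset\Gamma$ be open and put $\ti O=\varkappa(O)$. For (b), put $O=\{a>0\}\cap R$ and $\ti O=\{\ti a>0\}\cap\ti R$. In both cases $f_\theta$ vanishes on $O$ if and only if $Uf_\theta$ vanishes on $\ti O$. In (a) this is \eqref{trace}. In (b) it holds because $U$ intertwines the spectral projections of $a$ and $\ti a$.

Lemma \ref{control} now gives $U1_{O^T}U^*=1_{\ti O^T}$ for all $T>0$. Integrating $1-1_{O^T}$ in $T$, we get $Ud(\cdot,O)U^*=\ti d(\cdot,\ti O)$. This proves (b). For (a), let $O$ shrink to $z$.
\end{proof}

\section{Global isometry}\label{global}

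\subsection{The distance functions generate $C(N)$}

The next statement concerns a single space. It uses only the continuity of $g$ up to $\Sigma$ from each side.

\begin{proposition}\label{algebra}
Let $\A\subset C(N)$ be a closed unital subalgebra which contains $d(\cdot,z)$ for all $z\in\Gamma$. Suppose that $\A$ contains $d(\cdot,\{a>0\})$ whenever $a\in\A$ and $\{a>0\}\ne\emptyset$. Then $\A=C(N)$.
\end{proposition}

Call $F(x)=\{y:a(y)=a(x)\text{ for all }a\in\A\}$ the \emph{fibre} of $x$. Since $\A$ is separable, each fibre $F$ is the zero set of some $a\in\A$ with $a\ge0$. The functions $d(\cdot,\{a<1/j\})$ belong to $\A$ and converge uniformly to $d(\cdot,F)$. So $d(\cdot,F)\in\A$, and the fibres are equidistant:
\begin{equation}\label{equi}
d(x,F)=d(\hat x,F)\qquad\text{for every fibre $F$ and every }\hat x\in F(x).
\end{equation}
Let $G=\{x:F(x)=\{x\}\}$. It contains $\Gamma$, and it is closed by \eqref{equi}. By the Stone--Weierstrass theorem, it suffices to show that $G=N$. We shall see that small fibres must be points, much as in Newman's theorem on small orbits \cite{Ne}.

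\begin{lemma}\label{half}
Let $p\in R$ be the centre of a coordinate ball or half-ball. Suppose that $g$, restricted to $\{x_n>0\}$, is continuous up to $\{x_n=0\}$, and that the part $K=\{x_n\le0\}$ of the chart lies in $G$. Then $G$ contains a neighbourhood of $p$.
\end{lemma}

\begin{proof}
After a linear change of coordinates preserving $\{x_n>0\}$, the upper metric is Euclidean at $p$. Fix a small $\eta>0$. Shrink the chart so that lengths in $\{x_n>0\}$ are within a factor $1\pm\eta$ of Euclidean lengths. Below, $C$ does not depend on $\eta$, and $x$ is so close to $p$ that paths leaving the chart are too long to matter.

\emph{Fibres are small.} We claim that
\begin{equation}\label{small}
|\hat x-x|\le C\sqrt\eta\,x_n\qquad\text{if }x_n>0,\quad\hat x\in F(x).
\end{equation}
Put $h=x_n$ and $z=x-he_n\in K$. Points of $K$ are fibres, so $\hat x\notin K$, and \eqref{equi} gives
\[
d(\hat x,z)\le(1+\eta)h,\qquad d(\hat x,K)\ge(1-\eta)h .
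\]
The second inequality implies $\hat x_n\ge(1-2\eta)h$. Take a path from $\hat x$ to $z$ of length at most $(1+2\eta)h$. Its part before the first contact with $K$ has length at least $(1-\eta)h$, so the rest has length at most $3\eta h$. Hence $|\hat x-z|\le(1+C\eta)h$, and
\[
|\hat x-x|^2=|\hat x-z|^2-2h\hat x_n+h^2\le C\eta h^2 .
\]

\emph{Non-trivial fibres grow.} Suppose that $\hat x\in F(x)$, and that $e=x-\hat x$ has length $\delta>0$. By \eqref{small}, $\delta$ is much smaller than $x_n$. So on the ball of radius $10\delta$ about $x$, the distance $d$ is within a factor $1\pm\eta$ of the Euclidean distance. Put $y=x+2e$, and let $\hat y$ be a point of $F(y)$ nearest to $\hat x$. By \eqref{equi},
\[
d(\hat x,\hat y)=d(x,F(y))\le\min\big(d(x,y),\,d(x,\hat y)\big).
\]
The first bound puts $\hat y$ in that ball. The second then gives $(\hat y-\hat x)\cdot e\le(\frac12+C\eta)\delta^2$. But $(y-\hat x)\cdot e=3\delta^2$. Therefore
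\[
|y-\hat y|\ge2\delta,\qquad|y-x|=2\delta .
\]

Iterating, we obtain pairs $x^j,\hat x^j$, each lying in one fibre, with $x^0=x$. Their separations $\delta_j$ satisfy $\delta_{j+1}\ge2\delta_j$ and
\[
|x^{j+1}-x|\le2\sum_{i\le j}\delta_i\le4\delta_j\le4C\sqrt\eta\,x^j_n .
\]
For small $\eta$, induction gives $|x^j-x|\le x_n/2$ for all $j$, so the iteration never stops. By \eqref{small} the $\delta_j$ are bounded, which contradicts $\delta_j\ge2^j\delta$. Hence $F(x)=\{x\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{algebra}]
Let $G^\circ$ be the interior of $G\cap R$ in $R$. It is non-empty: if $\Gamma\subset\p R$, apply Lemma \ref{half} at a point of $\Gamma$.

Suppose that a component $W$ of $R\setminus\Sigma$ meets $G^\circ$ but is not contained in it. Then some small open coordinate ball in $G^\circ$ has a boundary point $p\in W\setminus G^\circ$. Flatten the sphere near $p$ and apply Lemma \ref{half}. This gives $p\in G^\circ$, a contradiction. So $G^\circ$ contains every component that it meets.

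If $p\in\Sigma$ is in the closure of $G^\circ$, it follows that one closed side of $\Sigma$ near $p$ lies in $G$. Then $p\in G^\circ$, trivially if $p\in\p R$ and by Lemma \ref{half} otherwise. Thus $G^\circ$ is open and closed in the connected set $R$. Hence $G\supset R$, and so $G=N$.
\end{proof}

\subsection{Construction of the isometry}

\begin{proposition}\label{iso}
Under the assumptions of section \ref{dist}, there are an isometry $X:N\to\ti N$ with $X|_\Gamma=\varkappa$ and a measurable function $q$, non-zero a.e., such that
\[
(Uv)\circ X=v/q\quad\text{for }v\in L^2(\mu),\qquad X^*\ti\mu=q^2\mu .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{closure} and Proposition \ref{algebra}, $\A=C(N)$ and $\ti\A=C(\ti N)$. So $\ti a=a\circ X^{-1}$ for a homeomorphism $X:N\to\ti N$. Every open set has the form $\{a>0\}$. Hence, by Lemma \ref{closure}(b), $X$ preserves distances to open sets, and it is an isometry. Lemma \ref{closure}(a) gives $X|_\Gamma=\varkappa$.

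For continuous $v$ we have $Uv=(v\circ X^{-1})U1$. As $U$ is unitary, $X_*\mu=(U1)^2\ti\mu$ and $U1\ne0$ a.e. Put $1/q=(U1)\circ X$ and extend the formula by density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to prove that $q=1$. The isometry $X$ preserves Hausdorff measure. So $q^2=(\ti\rho\circ X)/\rho$ is bounded above and below. The map $X$ also preserves pointwise Lipschitz constants. By the density of Lipschitz functions, composition with $X$ maps $H^1(\ti\M)$ into $H^1(\M)$ and preserves the length of the gradient.

Since $U$ maps $\cH$ onto $\ti\cH$ and preserves the forms, we have $v/q\in H^1(\M)$ for $v\in\cH$, and
\[
\int\langle\nabla(v/q),\nabla(w/q)\rangle_g\,q^2\,d\mu=\int\langle\nabla v,\nabla w\rangle_g\,d\mu,\qquad v,w\in\cH .
\]
Taking for $v$ a cut-off function, we see that $1/q$, and hence $q$, is in $H^1_{\rm loc}(R)$. Now use the identity
\begin{equation}\label{doob}
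q^2\langle\nabla(v/q),\nabla(w/q)\rangle=\langle\nabla v,\nabla w\rangle-\langle\nabla q,\nabla(vw/q)\rangle .
\end{equation}
Given a Lipschitz function $\zeta$ with compact support in $R$, take $w=q\zeta$, and let $v$ be a cut-off equal to $1$ on $\supp\zeta$. We get $\int\langle\nabla q,\nabla\zeta\rangle_g\,d\mu=0$. Thus $q$ is continuous on $R$, and $q-1$ is a time-independent wave.

We have $\vp_1=q\,(\ti\vp_1\circ X)$, while $\vp_1=\ti\vp_1\circ X$ on $\Gamma$. By Proposition \ref{cone}, applied to $\cos(t\sqrt{\lambda_1})\vp_1$, the function $\vp_1$ does not vanish identically on $\Gamma$. So $q=1$ on a non-empty open subset of $\Gamma$. Proposition \ref{cone} with large $T$ now gives $q\equiv1$.

Therefore $X_*\mu=\ti\mu$, $\ti\vp_k\circ X=\vp_k$ and $\ti\cH\circ X=\cH$. Finally, the closure of $D$ in $N$ is the common zero set of the continuous functions in $\cH$, so it corresponds to the closure of $\ti D$.
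\end{proof}

\section{Further generalizations and counterexamples}\label{further}

\subsection{Other singular spaces}

\begin{theorem}\label{general}
Let $R$ and $\ti R$ be piecewise Osgood manifolds satisfying {\rm(H)}, with $1\in\cH$ and $1\in\ti\cH$. If their spectral data on open subsets of $R,\ti R$, or of $\p R,\p\ti R$, are equivalent, then there is a measure-preserving isometry $N\to\ti N$ extending $\varkappa$.
\end{theorem}

\begin{proof}
The first eigenfunctions are constants, and they agree on $\Gamma$. So $U1=1$, and $q=1$ in Proposition \ref{iso}.
\end{proof}

By Proposition \ref{cone}, eigenfunctions with a common eigenvalue remain linearly independent on $\Gamma$. Hence the heat kernel on $\Gamma\times\Gamma\times\R_+$ determines the spectral data. The spaces of \cite[Theorem 1.2]{HL} are compact RCD spaces with an open, weakly convex, weighted Lipschitz Riemannian part $R$ of full measure. Weak convexity makes such a space the completion of $R$. Theorem \ref{general} therefore covers them, and it makes no use of the curvature bound.

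\subsection{Proof of Theorem \ref{sharp}}

(a) We use the following theorem of Mandache \cite{Ma}; see also \cite[\S1]{Je}. If $\int_0^1ds/\omega<\infty$, there are a uniformly elliptic symmetric matrix $a$ on $\R^3$ with modulus $\omega$ and a smooth solution $u\not\equiv0$ of $\dv(a\nabla u)=0$ that vanishes on a half-space. Adding variables, we get the same in $\R^n$. We turn this into a change of gauge, as Daud\'e, Kamran and Nicoleau \cite{DKN} did at zero frequency.

Let $\M$ be a cube on which $u\not\equiv0$, with one face $\gamma$ in the interior of the half-space. Let $D$ be the union of the other faces, and let $\Gamma\subset\gamma$. Put $g=a^{-1}$ and $\rho=\sqrt{\det a}$, so that $\mu$ is Lebesgue measure. For small $\ve$, put $q=1+\ve u>0$ and $\ti\rho=q^2\rho$.

The map $v\mapsto v/q$ is unitary from $L^2(\mu)$ to $L^2(\ti\mu)$ and preserves $\cH$. It also preserves the form. Indeed, the last term in \eqref{doob} integrates to zero, because $q$ solves the equation, $\nabla q=0$ near $\gamma$, and $vw=0$ on $D$. Since $q=1$ on $\gamma$, the LBSD are equivalent. But $\ti\mu(\M)=\int(1+\ve u)^2dx$ is a non-constant polynomial in $\ve$, so it differs from $\mu(\M)$ for a suitable small $\ve$.

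\medskip
(b) We use transplantation, a familiar device for metric graphs (see, for example, \cite{KM}). Let $Y_{j,k}$ be the graph with unit edges which consists of a pendant edge at a vertex $v$, of $j$ edges from $v$ to a vertex $v_1$, and of $k$ edges from $v$ to a vertex $v_2$. For $j+k=6$, a function in $H^1(Y_{j,k})$ is a pair $(f_0,f)\in H^1([0,1];\R\times\R^6)$ with
\[
f(0)=f_0(0)\mathbf 1,\qquad f(1)\in W_{j,k}.
\]
Here $\mathbf 1=(1,\dots,1)$, and $W_{j,k}$ is the plane of vectors that are constant on the first $j$ coordinates and on the last $k$.

Both $W_{2,4}$ and $W_{3,3}$ contain $\mathbf 1$. So some orthogonal matrix $O$ fixes $\mathbf 1$ and maps $W_{2,4}$ onto $W_{3,3}$. The map $(f_0,f)\mapsto(f_0,Of)$ is unitary, intertwines the Laplacians, and is the identity on the pendant edge.

Multiply both graphs by a flat torus $\mathbb T^{n-1}$ and triangulate. The resulting polyhedra have equivalent spectral data on their whole boundary, which is the torus at the free end of the pendant edge. They are not homeomorphic, since only the first has points where exactly four sheets meet. \qed

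\subsection{Proof of Theorem \ref{two}}

We first recover the conformal structure. This step is a version of the theorem of Lassas and Uhlmann \cite{LU}, in isothermal coordinates as in \cite{ALP}. We then recover the area form.

Here $N$ is defined with any auxiliary piecewise flat metric. It is a compact surface with boundary. Let $S$ be its oriented double. This is a closed connected surface with an orientation-reversing involution $\iota$, such that $S/\iota=N$ and the fixed set of $\iota$ is $\p N$. By the measurable Riemann mapping theorem \cite[Ch.~5]{AIM}, the lift of $g$ makes $S$ a Riemann surface with quasiconformal charts. The involution $\iota$ is antiholomorphic, and $\mathbb D$ is the conformal Dirichlet integral. In these charts $\mu$ has a density in $L^p$ for some $p>1$.

For distinct $y,y'\in\Gamma$, let $u_{y,y'}$ be the $\iota$-invariant function of $\mu$-mean zero which is harmonic on $S\setminus\{y,y'\}$ and has the singularities $-\pi^{-1}\log|z|$ at $y$ and $\pi^{-1}\log|z|$ at $y'$. Green's formula gives
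\[
\int_Nu_{y,y'}\vp_k\,d\mu=\frac{\vp_k(y)-\vp_k(y')}{\lambda_k},\qquad k\ge2 .
\]
Hence, with $U\vp_k=\ti\vp_k$ as before,
\begin{equation}\label{dipole}
U1=1,\qquad Uu_{y,y'}=\ti u_{\varkappa y,\varkappa y'}.
\end{equation}
By the Gaussian heat kernel bounds \cite{SC}, $e^{-tA}u_{y,y'}\to u_{y,y'}$ pointwise off $y,y'$ as $t\to0$. So \eqref{trace} gives $\ti u_{\varkappa y,\varkappa y'}\circ\varkappa=u_{y,y'}$ on $\Gamma\setminus\{y,y'\}$.

\emph{The conformal structure.} Fix distinct $y_0,y_1\in\Gamma$. Near a point $x_0\in\Gamma$ close to $y_0$, the function $u_{y_0,y_1}$ is a real-analytic coordinate on $\Gamma$, and its counterpart is one on $\ti\Gamma$. Thus $\varkappa$ extends to a biholomorphic germ at $x_0$ which commutes with the involutions. An invariant harmonic function is determined by its values on a boundary arc. So, for $y\in\Gamma\setminus\{x_0,y_0,y_1\}$, this germ identifies the meromorphic functions
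\[
f_y=\p u_{y,y_0}/\p u_{y_0,y_1}
\]
with their counterparts on $\ti S$.

The $f_y$ generate the function field of $S$. Indeed, the field that they generate is pulled back from a compact Riemann surface by a branched covering $\Pi:S\to S'$. Let $Z$ be the finite set of zeros and poles of $\p u_{y_0,y_1}$, and take $y\notin\Pi^{-1}(\Pi(Z))$. Then $f_y$ has a simple pole at $y$ and no other pole outside $Z$. So $y$ is the only point of its fibre and $\Pi$ is unramified there. Hence $\deg\Pi=1$.

The same holds on $\ti S$. The two function fields are therefore isomorphic, and the germ extends to a biholomorphism $X:S\to\ti S$ commuting with the involutions. By analytic continuation, $\ti u_{\varkappa y,\varkappa y_0}\circ X=u_{y,y_0}$. Comparing the poles gives $X|_\Gamma=\varkappa$.

\emph{The area form.} Identify $N$ with $\ti N$ by $X$. Fix a closed arc $\Gamma_0\subset\Gamma\setminus\{x_0,y_0,y_1\}$. Let $\mathcal E$ be the closed span in $L^2(\mu+\ti\mu)$ of $1$ and the functions $u_{y,y_0}$, $y\in\Gamma_0$. By \eqref{dipole} and the unitarity of $U$, the measure $\mu-\ti\mu$ annihilates $uv$ for all $u,v\in\mathcal E$.

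Slit $S$ along $\Gamma_0$. This gives a compact bordered Riemann surface $S_0$ with $S_0/\iota=N$. Let $\mathcal F$ be the real algebra of functions holomorphic on $S_0$, up to and including its border, with $f\circ\iota=\bar f$. For $f\in\mathcal F$, the function $\re f$ is continuous on $N$ and harmonic inside. Its normal derivative is integrable and is supported in $\Gamma_0$. By Green's representation formula, $\re f\in\mathcal E$. Hence $\mu-\ti\mu$ annihilates
\[
\re(f\bar h)=2\re f\,\re h-\re(fh),\qquad f,h\in\mathcal F .
\]
These functions span a unital subalgebra of $C(N)$. It separates points, because holomorphic functions on $S_0$ take arbitrary values at finitely many points and can be symmetrized. By the Stone--Weierstrass theorem, $\mu=\ti\mu$.

So $X$ is conformal and preserves area, which means that $X^*\ti g=g$ a.e. In the original charts $X$ and $X^{-1}$ are quasiconformal with bounded differentials. They are therefore Lipschitz. \qed

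\subsection{Open problems}

\begin{description}
\item[(i)] Let $n\ge3$, $\rho=1$ and $D=\emptyset$. Do the LBSD determine a metric that is only H\"older continuous, or only bounded and measurable? Unique continuation fails in these classes, but the construction of Theorem \ref{sharp}(a) does not apply.

\item[(ii)] In Theorem \ref{sharp}(b) the sheets that meet along a face induce the same metric on it. Does uniqueness hold for branched polyhedra when the induced metrics are pairwise different?

\item[(iii)] Our results are qualitative. How does the stability of the inverse problem depend on the Osgood modulus?
\end{description}

\begin{thebibliography}{99}

\bibitem{AKKLT} M. Anderson, A. Katsuda, Y. Kurylev, M. Lassas, M. Taylor, Boundary regularity for the Ricci equation, geometric convergence, and Gel'fand's inverse boundary problem, Invent. Math. \textbf{158} (2004), 261--321.

\bibitem{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.

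\bibitem{ALP} K. Astala, M. Lassas, L. P\"aiv\"arinta, Calder\'on's inverse problem for anisotropic conductivity in the plane, Comm. PDE \textbf{30} (2005), 207--224.

\bibitem{Bel} M. Belishev, An approach to multidimensional inverse problems for the wave equation, Dokl. Akad. Nauk SSSR \textbf{297} (1987), 524--527.

\bibitem{BelW} M. Belishev, An unitary invariant of semi-bounded operator and its application to inverse problems, arXiv:1004.1646.

\bibitem{BK} M. Belishev, Y. Kurylev, To the reconstruction of a Riemannian manifold via its spectral data (BC-method), Comm. PDE \textbf{17} (1992), 767--804.

\bibitem{BKL} R. Bosi, Y. Kurylev, M. Lassas, Stability of the unique continuation for the wave operator via Tataru inequality and applications, J. Differential Equations \textbf{260} (2016), 6451--6492.

\bibitem{DKN} T. Daud\'e, N. Kamran, F. Nicoleau, On non-uniqueness for the anisotropic Calder\'on problem with partial data, Forum Math. Sigma \textbf{8} (2020); arXiv:1901.10467.

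\bibitem{GT} D. Gilbarg, N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{HL} S. Honda, J. Lu, Gel'fand's inverse problem under Ricci curvature bounds, arXiv:2602.14527.

\bibitem{Je} C. Jeznach, Elliptic unique continuation below the Lipschitz threshold, arXiv:2507.23614.

\bibitem{KK} A. Kirpichnikova, Y. Kurylev, Inverse boundary spectral problem for Riemannian polyhedra, arXiv:math/0701911 (the version referred to here); Math. Ann. \textbf{354} (2012), 1003--1028.

\bibitem{KM} P. Kurasov, J. Muller, On isospectral metric graphs, arXiv:2112.04230.

\bibitem{LU} M. Lassas, G. Uhlmann, On determining a Riemannian manifold from the Dirichlet-to-Neumann map, Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001), 771--787.

\bibitem{LL} C. Laurent, M. L\'eautaud, Quantitative unique continuation for operators with partially analytic coefficients. Application to approximate control for waves, J. Eur. Math. Soc. \textbf{21} (2019), 957--1069.

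\bibitem{Ma} N. Mandache, On a counterexample concerning unique continuation for elliptic equations in divergence form, Math. Phys. Anal. Geom. \textbf{1} (1998), 273--292.

\bibitem{Ne} M. H. A. Newman, A theorem on periodic transformations of spaces, Quart. J. Math. \textbf{2} (1931), 1--8.

\bibitem{O1} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch, preprint, 2026, github.com/openai/math.

\bibitem{O2} OpenAI, Nonuniqueness for bounded measurable scalar conductivities in three dimensions, preprint, 2026, github.com/openai/math.

\bibitem{SC} L. Saloff-Coste, Uniformly elliptic operators on Riemannian manifolds, J. Differential Geom. \textbf{36} (1992), 417--450.

\bibitem{Sj} J. Sj\"ostrand, Singularit\'es analytiques microlocales, Ast\'erisque \textbf{95} (1982).

\bibitem{Tar} S. Tarama, Local uniqueness in the Cauchy problem for second order elliptic equations with non-Lipschitzian coefficients, Publ. RIMS \textbf{33} (1997), 167--188.

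\bibitem{Ta} D. Tataru, Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem, Comm. PDE \textbf{20} (1995), 855--884.

\end{thebibliography}
\end{document}
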